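\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Tick}{\mathsf{Tick}}
\newcommand{\Job}{\mathsf{Job}}
\newcommand{\Find}{\mathsf{Find}}
\newcommand{\Refresh}{\mathsf{Refresh}}
\newcommand{\Eval}{\mathsf{Evaluate}}
\newcommand{\Get}{\mathsf{Get}}
\newcommand{\Raise}{\mathsf{Raise}}
\newcommand{\ins}{\mathrm{ins}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\val}{\mathit{val}}

\title{Optimal Wait-Free Counters\\ from Read/Write Registers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study how many steps $n$ asynchronous processes need to maintain an exact shared counter using only atomic reads and writes. For polynomially many increments, the best known wait-free counter is due to Aspnes, Attiya and Censor-Hillel (2009) and takes $O(\log^2 n)$ steps per increment. For executions of arbitrary length, the best known amortized bound, due to Baig, Hendler, Milani and Travers (2019), is also $O(\log^2 n)$. In both settings the known lower bound is $\Omega(\log n)$.

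We close both gaps with one deterministic wait-free linearizable counter. In an execution with $m$ increments, each operation takes $O(\log n+\min\{n,\log m\})$ steps, the amortized cost is $O(\log n)$, and registers hold $O(\log(n+m))$ bits.

The main ingredient is a way to carry an update up a tree at a constant cost per level, even though slow processes may overwrite any entry. It is a concurrent form of fractional cascading, kept in balance by a procedure that simulates itself.
\end{abstract}

\section{Introduction}

A shared counter supports two operations: an \emph{increment} adds one to its value, and a \emph{read} returns the value. The counter is used by $n$ asynchronous processes, which communicate by reading and writing atomic registers. An implementation should be \emph{linearizable}~\cite{HW90}, meaning that each operation appears to happen at one moment between its start and its end. It should also be \emph{wait-free}~\cite{Her91}, meaning that each operation terminates no matter how the other processes are delayed. The main complexity measure is the number of register accesses, or \emph{steps}, per operation, either in the worst case or amortized over an execution.

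There is a simple counter with $O(n)$ steps per operation: each process keeps the number of its own increments in a register, and a read sums these registers. Jayanti, Tan and Toueg~\cite{JTT00} showed that $\Omega(n)$ steps are necessary in the worst case. However, their executions are very long. Aspnes, Attiya and Censor-Hillel~\cite{AAC12} constructed a counter in which, after $m$ increments, a read takes $O(\min\{n,\log m\})$ steps and an increment takes $O(\min\{n,\log n\log m\})$ steps. For $m$ polynomial in $n$ these bounds are $O(\log n)$ and $O(\log^2 n)$. Baig, Hendler, Milani and Travers~\cite{BHMT23} extended this approach and obtained amortized cost $O(\log^2 n)$ in executions of arbitrary length.

The lower bounds are smaller by a logarithmic factor. A deterministic counter that supports $m$ increments needs $\Omega(\min\{n,\log m\})$ steps for some operation~\cite{AAC12}, see also~\cite{ACAH16}. Hendler and Khait~\cite{HK14} proved that if reads take $O(\log n)$ steps, then increments need $\Omega(\log n)$ steps. Attiya and Hendler~\cite{AH10} proved an amortized lower bound of $\Omega(\log n)$. None of these bounds restricts the size of registers.

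Better upper bounds are known for variants of the problem. With load-linked/store-conditional instructions, Jayanti's $f$-arrays~\cite{Jay02} give a counter with $O(\log n)$ steps per operation. Alistarh et al.~\cite{AACGZ11} used sorting networks to get a counter of logarithmic expected cost, but it is randomized and not linearizable. There are also faster deterministic counters that return only a multiplicative approximation~\cite{HKMT21}. For exact deterministic counting with reads and writes, the gap between $\log n$ and $\log^2 n$ has, to our knowledge, remained open both in the worst-case and in the amortized setting.

\paragraph*{Our results.} We show that the lower bounds are tight.

\begin{theorem}\label{thm:main}
There is a deterministic wait-free linearizable counter for $n$ processes from read/write registers such that, in every execution in which at most $m$ increments are started,
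\begin{enumerate}
\item each operation takes $O(\log n+\min\{n,\log m\})$ steps;
\item the total number of steps is $O(\log n)$ times the number of operations started;
\item each register holds $O(\log(n+m))$ bits.
\end{enumerate}
The algorithm does not depend on $m$.
\end{theorem}

By the results above, the first bound is optimal for all $m\geq n$, and the second bound is optimal as well. For polynomially many increments, both operations take $O(\log n)$ steps.

The counter of~\cite{AAC12} is a binary tree of additions with a max register in each node, and an increment pays $O(\log m)$ steps on each level. Our second result shows that one can pay this cost once for the whole tree. By a \emph{formula} we mean a rooted tree in which each leaf $\ell$ is a register $X_\ell$ and each internal node applies an arbitrary fixed function, its \emph{gate}, to its at most two children. Processes write to the leaves directly.

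\begin{theorem}\label{thm:formula}
For every formula $\Phi$ of depth $d\geq 1$ there are deterministic wait-free procedures $\Refresh(\ell)$ and $\Eval$ with the following property. Each call of $\Eval$ returns $\Phi(x)$, where for each leaf $\ell$ the value $x_\ell$ is the content of $X_\ell$ at some time that is
\begin{itemize}
\item not later than the end of this call, and
\item not earlier than the start of any $\Refresh(\ell)$ that ended before this call started.
\end{itemize}
If $\Refresh$ is called at most $m$ times, then both procedures take $O(d+\min\{n,\log m\})$ steps.
\end{theorem}

In the proof, each node keeps a list of versions, and each version points to nearly current versions in the neighboring nodes. This is the idea of fractional cascading~\cite{CG86} and of node copying in persistent data structures~\cite{DSST89}. In the sequential setting Brodal~\cite{Bro96} achieved constant worst-case update time for such structures. Our task is to do this when processes stall and cannot agree on the content of a version. We solve it with a procedure that creates a version and also performs one instruction of a background job, where the job consists of calls of the same procedure. Letting several processes run one program is familiar from the simulation of Borowsky and Gafni~\cite{BG93}, and self-simulation was used by G\'acs~\cite{Gac86} for cellular automata. Unlike in~\cite{BG93}, our simulating processes never have to agree.

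The guarantee of Theorem~\ref{thm:formula} is weaker than linearizability. To deduce Theorem~\ref{thm:main}, we label each increment with the value that it sees when it starts. Additional formulas then compute from the labels how large the counter has to be.

Section~\ref{sec:prelim} describes the model and three elementary tools. We prove Theorem~\ref{thm:formula} in Section~\ref{sec:formula} and Theorem~\ref{thm:main} in Section~\ref{sec:counter}. Section~\ref{sec:conclusion} lists the remaining questions.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. Processes are numbered $0,\ldots,n-1$, and we assume $n,m\geq 2$.

\subsection{Shared Memory}

The memory consists of countably many atomic registers with given initial values, and every process can read and write every register. An \emph{execution} is a finite sequence of steps, interleaved arbitrarily. \emph{Time} $\tau$ is the moment just after step number $\tau$, and time $0$ is the initial moment. An operation starts with its first step and ends with its last step. It \emph{lies within} $(\theta,\tau]$ if it starts after time $\theta$ and ends by time $\tau$. A process runs one operation at a time.

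An execution is \emph{linearizable} if the finished operations, together with some of the unfinished ones, can be arranged in a sequence with two properties. The sequence is a correct sequential history of the object, and an operation that ends before another one starts precedes it in the sequence.

A \emph{max register} is initially $0$, and its read returns the largest value written so far. We use the following result.

\begin{theorem}[\cite{AAC12}]\label{thm:max}
For every $k$ there is a deterministic wait-free linearizable max register with values in $\{0,\ldots,k-1\}$ that uses one-bit registers and takes at most $\lceil\log k\rceil$ steps per operation.
\end{theorem}

As usual, linearizability lets us treat operations on these max registers as single steps in correctness proofs. In complexity bounds we charge their full cost.

\subsection{Clocks}

\begin{definition}
A \emph{clock} is an array of registers $A[0],A[1],\ldots$ that is used as follows. Initially $A[0]$ is nonempty and all other entries hold the empty value $\bot$. Only nonempty values are written, and $A[t]$ is written only if $t\geq 1$ and $A[t-1]$ is nonempty. The \emph{position} $c_A(\tau)$ is the largest index of a nonempty entry at time $\tau$.
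\end{definition}

An entry may be overwritten many times, but the nonempty entries always form a prefix, and the position never decreases. The position can be found by doubling search. As in~\cite{AAC12}, a linear scan takes over when the search becomes too long.

\begin{lemma}\label{lem:find}
At the price of one extra step after each write to a clock $A$, there is a procedure $\Find(A)$ with the following properties. A call that starts at step $\theta$ and ends at step $\tau$ returns $c$ with $c_A(\theta)\leq c\leq c_A(\tau)$. It takes $O(\min\{n,\log(2+c-f)\})$ steps, where $f$ is the result of the previous call of $\Find(A)$ by the same process, or $0$ if there is none.
\end{lemma}

\begin{proof}
Read $A[f+2^j]$ for $j=0,1,\ldots,n$ until an empty entry appears. If one appears, run a binary search between it and the previous probe (or $f$, if $j=0$). This gives $c$ such that $A[c]$ is nonempty and $A[c+1]$ was seen empty during the call. Return $c$. The cost is $O(j+1)$, and $c-f\geq 2^{j-1}$ if $j\geq 1$.

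For the remaining case we use the extra steps. Right after each write to $A$, a process announces, in a register of its own, the largest index at which it has written to $A$. Suppose that all probes were nonempty, and let $\tau'$ be the time of the last one. Read the $n$ announcements and let $e$ be their maximum. Then read $A[e],\ldots,A[e+n]$ and return the largest index $c$ seen nonempty. Each index in $(e,c_A(\tau')]$ has a write that was made but not yet announced at time $\tau'$, and each process has at most one such write. Hence $c_A(\tau')\leq e+n$, and so $c\geq c_A(\tau')\geq f+2^n$. The cost is $O(n)$.
\end{proof}

\subsection{Publishing a Growing Number}

We publish the value of the counter in a sequence of bounded max registers, following Baig et al.~\cite{BHMT23}.

\begin{lemma}\label{lem:level}
There are procedures $\Get$ and $\Raise(y)$ and, for each execution, a non-decreasing integer function $M(\tau)$ with $M(0)=0$ such that:
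\begin{enumerate}
\item[(a)] a $\Get$ that starts at step $\theta$ and ends at step $\tau$ returns a value in $[M(\theta),M(\tau)]$;
\item[(b)] if $\Raise(y)$ ends at step $\tau$, then $M(\tau)\geq y$;
\item[(c)] if $M(\tau)>M(\tau-1)$, then step $\tau$ belongs to a call $\Raise(y)$ with $y\geq M(\tau)$.
\end{enumerate}
A $\Get$ takes one $\Find$ on a fixed clock $F$ and $O(\log n)$ other steps. So does a $\Raise(y)$ that starts at step $\theta$, provided that $y\leq M(\theta)+n$. The position of $F$ is at most $M$ at all times.
\end{lemma}

\begin{proof}
Take max registers $M_0,M_1,\ldots$ with values in $\{0,\ldots,n-1\}$. Define $M(\tau)$ as $nq$ plus the value of $M_q$ at time $\tau$, where $q=c_F(\tau)$. This function is non-decreasing.

The procedure $\Get$ computes $q=\Find(F)$, reads $M_q$, and returns $nq$ plus the result. If $q>c_F(\theta)$, then already $nq>M(\theta)$. If $q=c_F(\theta)$, the lower bound in (a) holds because $M_q$ does not decrease. The upper bound is symmetric.

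The procedure $\Raise(y)$ computes $q=\lfloor y/n\rfloor$ and $c=\Find(F)$. If $c<q$, it writes $1$ to $F[c+1],\ldots,F[q]$ in this order. Then it writes $y\bmod n$ to $M_q$. This gives (b). When $F[j]$ is first written, $M_j$ is still $0$, so $M$ becomes $nj\leq y$. When the write to $M_q$ changes $M$, it becomes $y$. This gives (c). Finally, $y\leq M(\theta)+n$ implies $q\leq c+1$.
\end{proof}

\subsection{A Criterion for Linearizability}

Increments are interchangeable, so we are free to decide which increment accounts for which unit of the value. We do this by the standard earliest-deadline rule.

\begin{lemma}\label{lem:criterion}
Consider an execution of a counter and a non-decreasing integer function $M$ with $M(0)=0$. Suppose that for all $\theta\leq\tau$:
\begin{enumerate}
\item[(i)] at least $M(\tau)$ increments have started by time $\tau$;
\item[(ii)] at most $M(\tau)-M(\theta)$ increments lie within $(\theta,\tau]$;
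\item[(iii)] a read that starts at step $\theta$ and ends at step $\tau$ returns a value in $[M(\theta),M(\tau)]$.
\end{enumerate}
Then the execution is linearizable.
\end{lemma}

\begin{proof}
Let $\tau_k$ be the first time at which $M\geq k$; in particular, $\tau_0=0$. For $k=1,2,\ldots$, up to the final value of $M$, consider the increments that have started by time $\tau_k$ and have not been chosen yet. By (i) there is at least one. Choose as $I_k$ the one that ends first, where unfinished increments end at $\infty$.

We claim that an increment $I$ that ends at step $\tau$ equals $I_k$ for some $k\leq M(\tau)$. Suppose not. Let $j\leq M(\tau)$ be the largest index such that $I_j$ ends after $\tau$, or $j=0$ if there is none. The increments $I,I_{j+1},\ldots,I_{M(\tau)}$ all end by time $\tau$. None of them has started by time $\tau_j$: this is trivial for $j=0$, and otherwise it would have been preferred to $I_j$. Thus $M(\tau)-j+1$ increments lie within $(\tau_j,\tau]$. Since $M(\tau_j)\geq j$, this contradicts (ii).

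So every finished increment is chosen, and $\tau_k$ lies between the start and the end of $I_k$. Assign the time $\tau_k$ to $I_k$. To a read that starts at step $\theta$ and returns $y$, assign the time $\max\{\theta,\tau_y\}$. By (iii), this time is not later than the end of the read, and not later than $\tau_{y+1}$ if the latter exists. List $I_1,I_2,\ldots$ and insert the reads that return $y$, ordered by their assigned times, after exactly $y$ increments. This history is correct. The assigned times do not decrease along it, so it respects the order of non-overlapping operations.
\end{proof}

\section{Maintaining a Formula}\label{sec:formula}

This section contains the proof of Theorem~\ref{thm:formula}.

\subsection{Proof Strategy}

If each node stored its value in one register, a slow process could replace a recent value with an old one. So we give each node $v$ a clock $R_v$ and store successive versions of its value in successive entries. Whoever writes $R_v[t]$ must first see that $R_v[t-1]$ is nonempty, and only then look at the children. Different writers may put different values into $R_v[t]$, but all these values were computed after $R_v[t-1]$ first appeared. Hence, once an update is safely stored in a child, two more ticks of the parent's clock store it safely in the parent.

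The expensive part is to find the positions of the clocks, since one search per level again gives $d\log m$ steps. To avoid it, we store in each entry \emph{hints} about the positions of the neighboring clocks. The hints are accurate up to a constant if the clocks are \emph{coupled}, that is, if no clock can advance far while one of its neighbors stands still.

To couple the clocks, each node has to make its neighbors tick from time to time. These ticks may require further ticks, and a process cannot afford to follow the whole cascade. Instead, each node has a background job that ticks its neighbors, and each tick performs \emph{one instruction} of this job. The ticks made by the job are ordinary ticks, so each of them performs one instruction of another job, and so on. However deep this nesting is, one instruction remains one instruction. Therefore a tick has constant length, a job has constant length, and a constant number of ticks completes a job.

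\subsection{Ticks and Jobs}\label{sec:ticks}

The \emph{neighbors} of a node are its parent and its children, so there are at most three of them. A nonempty entry of the array $R_v$ is a \emph{record}. It consists of an integer hint for each neighbor of $v$, a value, and a state of the program $\Job$ defined below. The initial record $R_v[0]$ has all hints equal to $0$, the initial value of the node $v$ in $\Phi$, and a finished job.

A program issues \emph{instructions} one at a time and receives a response to each. Its \emph{state} consists of its place in the code and its local variables, including those of the call in progress. We write $\ins(\sigma)$ for the instruction issued in state $\sigma$, and $\nxt(\sigma,\rho)$ for the state after response $\rho$. Besides reads and writes, there are three instructions that do not touch the shared memory:
\begin{itemize}
\item $\mathsf{start}(v,h)$ returns the initial state of $\Job(v,h)$;
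\item $\mathsf{advance}(\sigma,\rho)$ returns $\nxt(\sigma,\rho)$;
\item $\mathsf{idle}$ does nothing.
\end{itemize}
We count these as steps of the execution too. Let $J=128$.

\medskip
\noindent\textbf{Program} $\Tick(v,t)$, for $t\geq 1$.
\begin{enumerate}
\item Read $r\gets R_v[t-1]$. If $r=\bot$, stop.
\item For each neighbor $u$ of $v$, let $h_u$ be the hint for $u$ in $r$. Then, for $b=128,64,\ldots,2,1$, read $R_u[h_u+b]$ and, if it is nonempty, set $h_u\gets h_u+b$.
\item If $v$ is a leaf, read $\val\gets X_v$. Otherwise read $R_u[h_u]$ for each child $u$, and let $\val$ be the gate of $v$ applied to the values in these records.
\item If $t\equiv 1\pmod J$, set $\sigma\gets\mathsf{start}(v,h)$. Otherwise let $\sigma$ be the job state in $r$.
\item Issue the instruction $\ins(\sigma)$, and let $\rho$ be the response.
\item Set $\sigma'\gets\mathsf{advance}(\sigma,\rho)$.
\item Write the record $(h,\val,\sigma')$ to $R_v[t]$, and return $h$.
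\end{enumerate}

\noindent\textbf{Program} $\Job(v,h)$. For each neighbor $u$ of $v$, in a fixed order, run $\Tick(u,h_u+1)$. After that the job is \emph{finished} and issues $\mathsf{idle}$ forever.
\medskip

We will see that line 3 never reads an empty entry; formally, let $\val$ be arbitrary in that case. The definition is not circular. A state is a finite nested tuple. The function $\nxt$ only processes a response and moves to the next instruction. The function $\ins$ is recursive only in line 5, where it is applied to a proper part of the current state.

A call of $\Tick$ issues at most $1+3\cdot 8+2+1+1+1+1=31$ instructions. Hence
\begin{equation}\label{eq:joblength}
\text{a job is finished after at most } 93\leq J-1 \text{ instructions.}
\end{equation}

In this subsection and the next one, processes may call $\Tick$ with arbitrary arguments. We only assume that they do not write to the arrays $R_v$ outside these calls.

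Several processes may read the same record and continue its job in different ways. The next definition lets us follow one such branch.

\begin{definition}
A \emph{run} of a program is a subsequence of the steps of the execution, possibly taken by different processes, with the following property: if the program is started in its initial state and is given the responses of these steps, then it issues exactly the instructions of these steps. A run need not reach the end of the program.
\end{definition}

One step may belong to many runs.

\begin{lemma}\label{lem:runs}
\begin{enumerate}
\item[(a)] Every write to $R_v[t]$ is line 7 of some run of $\Tick(v,t)$.
\item[(b)] Let $\pi$ be a run of $\Tick(v,s+k)$ that has completed line 4, where $J$ divides $s$ and $1\leq k\leq J$. Then there are a run $\pi'$ of $\Tick(v,s+1)$ that has computed some hints $h$ in line 2, and a run of $\Job(v,h)$ with $k-1$ steps that leads to the state $\sigma$ of $\pi$. These $k-1$ steps come after line 2 of $\pi'$ and before the first step of $\pi$.
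\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (b), assuming that (a) holds for all writes before the first step of $\pi$. We use induction on $k$. For $k=1$, take $\pi'=\pi$ and the empty run. For $k>1$, the state $\sigma$ comes from the record that $\pi$ read in line 1. This record was written by a run $\pi^-$ of $\Tick(v,s+k-1)$, which ended before $\pi$ started. Take the run of the job given by the induction hypothesis for $\pi^-$, and append the step that $\pi^-$ made in line 5. The resulting run leads to the state $\sigma'$ of $\pi^-$, which is the state $\sigma$ of $\pi$.

Now we prove (a) by induction on time. Let step $\tau$ be a write to $R_v[t]$. The process that takes this step is inside a call of $\Tick$. The earlier steps of this call form a run $\pi_0$ whose next instruction is this write. If $\pi_0$ is not at line 7, then it is at line 5. In this case, by (b), its state $\sigma$ is reached by a run of a job whose steps precede $\tau$. This job is about to write, so it is inside a call of $\Tick$. The steps of that call form a run $\pi_1$ that precedes $\tau$ and has the same next instruction. The state of $\pi_1$ is a proper part of the state of $\pi_0$. So, repeating this argument, we arrive at a run that is at line 7. Appending step $\tau$ to it gives the required run.
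\end{proof}

Lemma~\ref{lem:runs}(a) has two immediate consequences. First, because of line 1, each $R_v$ is a clock. We denote its position by $c_v(\tau)$, and the time of the first write to $R_v[t]$ by $T_v(t)$, with $T_v(0)=0$. Second, in every run of $\Tick$, the entry $R_u[h_u]$ is nonempty from the moment at which $h_u$ gets its value. This follows by induction on time: $h_u$ is either copied from an initial record, or copied from a record written by an earlier run, or set to an index that was just seen nonempty.

\subsection{Coupling of Neighboring Clocks}

The next lemma is the core of the proof. Its first part says that hints are fresh, and its second part says that the clocks are coupled. Each part is needed to prove the other.

\begin{lemma}\label{lem:coupling}
Let $u$ and $v$ be neighbors.
\begin{enumerate}
\item[(a)] If a run of $\Tick(v,t)$ completes line 2 at step $\tau$, then it has $h_u\geq c_u(T_v(t-1))$.
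\item[(b)] If $\theta\leq\tau$ and $c_v(\tau)\geq c_v(\theta)+2J$, then $c_u(\tau)>c_u(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\tau$, for both parts and all ordered pairs of neighbors at once.

(a) Let $e=c_u(T_v(t-1))$. If $t=1$, then $e=0$ and there is nothing to prove. Let $t\geq 2$. The record $r$ was written by an earlier run of $\Tick(v,t-1)$, so by (a) its hint for $u$ is at least $c_u(T_v(t-2))$. The position of $R_v$ is the same at times $T_v(t-2)$ and $T_v(t-1)-1$. By (b), with $u$ and $v$ exchanged, the position of $R_u$ grows by less than $2J$ between these times. Step $T_v(t-1)$ does not change it. Thus the search in line 2 begins with $e-h_u<2J=256$.

The search takes place after time $T_v(t-1)$, so it sees every entry of $R_u$ with index at most $e$ as nonempty. Suppose that $e-h_u<2b$ before the probe with offset $b$. If $e-h_u\geq b$, then the probe succeeds and $h_u$ grows by $b$. So in any case $e-h_u<b$ after the probe. After the last probe we have $e-h_u<1$, as required.

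(b) Let $s$ be the multiple of $J$ with $c_v(\theta)<s\leq c_v(\theta)+J$. Then
\[
\theta<T_v(s)\qquad\text{and}\qquad T_v(s+J)\leq\tau .
\]
Take a run $\pi$ of $\Tick(v,s+J)$ that ends at step $T_v(s+J)$, and apply Lemma~\ref{lem:runs}(b) with $k=J$. We get a run $\pi'$ of $\Tick(v,s+1)$ with hints $h$, and a run of $\Job(v,h)$ with $J-1$ steps, all after line 2 of $\pi'$ and before $\tau$. By (a) for $\pi'$,
\[
h_u\geq c_u(T_v(s))\geq c_u(\theta).
\]
By~\eqref{eq:joblength}, the run of the job contains the whole call $\Tick(u,h_u+1)$. This call does not stop in line 1, because $R_u[h_u]$ was nonempty before the job started. So it writes to $R_u[h_u+1]$, and $c_u(\tau)\geq h_u+1>c_u(\theta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}

The procedure $\Eval$ computes $c=\Find(R_{\mathrm{root}})$ and returns the value in the record $R_{\mathrm{root}}[c]$.

\medskip
\noindent\textbf{Procedure} $\Refresh(\ell)$.
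\begin{enumerate}
\item Set $v\gets\ell$ and $c\gets\Find(R_\ell)$.
\item Call $\Tick(v,c+1)$, $\Tick(v,c+2)$ and $\Tick(v,c+3)$. Let $h$ be the result of the last call.
\item If $v$ is the root, stop. Otherwise let $w$ be the parent of $v$, set $c\gets h_w$ and $v\gets w$, and go to line 2.
\end{enumerate}

Whenever line 2 begins, $R_v[c]$ is nonempty, so each of the three calls writes its record. A call of $\Tick$ writes at most two records, one in line 5 and one in line 7. This gives the following bounds.

\begin{lemma}\label{lem:cost}
$\Refresh(\ell)$ takes one $\Find(R_\ell)$ and $O(d)$ other steps. $\Eval$ takes one $\Find(R_{\mathrm{root}})$ and one other step. If $\Refresh$ is called at most $m$ times, then every clock of the formula has position at most $6(d+1)m$.
\end{lemma}

Together with Lemma~\ref{lem:find}, this proves the step bound of Theorem~\ref{thm:formula}. It remains to check the returned value.

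For each write of a record, fix one run given by Lemma~\ref{lem:runs}(a). We define the \emph{$\ell$-time} of a record of $R_v$ for each leaf $\ell$ in the subtree of $v$. (A record here is identified with the write that produced it.) For an initial record, the $\ell$-time is $0$. For any other record of $R_\ell$, it is the time at which its run read $X_\ell$. For any other record of an internal node, it is the $\ell$-time of the record that its run read in line 3 from the child on the path to $\ell$. By induction on the height of $v$, the value in a record equals the value of the subformula at $v$ when each $X_\ell$ is taken at its $\ell$-time. Also, no $\ell$-time of a record is later than the write of that record.

Now fix a finished call $\Refresh(\ell)$ that started at step $\theta$. For each node $v$ on its path, let $a_v=c+2$, where $c$ is the number used for $v$ in line 2 of $\Refresh$. We claim that
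\begin{quote}
every record that is ever written to $R_v[t]$ with $t\geq a_v$ has $\ell$-time greater than $\theta$.
\end{quote}

Let $v=\ell$. By Lemma~\ref{lem:find} we have $a_\ell-2\geq c_\ell(\theta)$, so $T_\ell(t-1)>\theta$. The run that wrote the record read $X_\ell$ after it saw $R_\ell[t-1]$ nonempty, and the claim follows.

Suppose that the claim holds for $v$, and let $w$ be the parent of $v$. The number $a_w-2$ is the hint for $w$ returned by $\Tick(v,a_v+1)$. By Lemma~\ref{lem:coupling}(a),
\[
a_w-2\geq c_w(T_v(a_v)).
\]
Consider a run of $\Tick(w,t)$ with $t\geq a_w$ that writes a record. The last inequality gives $T_w(t-1)>T_v(a_v)$. By Lemma~\ref{lem:coupling}(a) again, this run has
\[
h_v\geq c_v(T_w(t-1))\geq a_v .
\]
So the record that it reads from $v$ has $\ell$-time greater than $\theta$. This proves the claim for $w$.

When $\Refresh(\ell)$ ends, the position of the root clock is at least $a_{\mathrm{root}}$. Hence every $\Eval$ that starts later reads a record with $\ell$-time greater than $\theta$. Theorem~\ref{thm:formula} follows.

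\subsection{Short Registers}

So far a record may be long, because job states contain other job states. We remove the nesting with pointers.

\begin{lemma}\label{lem:short}
Suppose that $\Refresh$ is called at most $m$ times, and that the names and the values of the nodes of $\Phi$ have at most $\lambda$ bits. Then Theorem~\ref{thm:formula} and Lemma~\ref{lem:cost} hold with registers of $O(\lambda+\log(ndm))$ bits.
\end{lemma}

\begin{proof}
Give each process an unlimited supply of \emph{cells}. A cell is a register that is written once, by its owner, and its address is the name of the owner together with a serial number. Wherever a job state occurs in a record, a variable, an instruction or a response, replace it with the address of a cell. The cell for $\sigma$ holds both $\sigma$ and $\ins(\sigma)$, with the job states inside them again replaced by addresses. One fixed cell holds the finished state for the initial records.

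The programs use job states only by copying them and through $\ins$, $\mathsf{start}$ and $\mathsf{advance}$. To obtain $\ins(\sigma)$, a process reads the cell of $\sigma$. To perform $\mathsf{advance}(\sigma,\rho)$, it reads the cell of $\sigma$ and computes the new state locally. If the new state is at line 5 of $\Tick$, then its instruction is copied from the cell to which its own variable $\sigma$ points. Otherwise its instruction is computed locally. The process writes the state and the instruction to a fresh cell and returns the address. It performs $\mathsf{start}$ in the same way. Thus each instruction takes $O(1)$ steps. A cell is written before its address is used and never changes, so each execution of this version corresponds to an execution of the original one with the same instructions and results.

Each process uses $O(dm)$ cells. So addresses, indices, node names and values all fit in a \emph{word} of $O(\lambda+\log(ndm))$ bits. A record now has at most five words. A response is at most a record. An instruction consists of $O(1)$ words and at most one record or response. A state consists of $O(1)$ words, records and responses. Hence every register holds $O(1)$ words.
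\end{proof}

\section{Counter Construction}\label{sec:counter}

We now prove Theorem~\ref{thm:main}.

\subsection{The Algorithm}

A first attempt is to sum the numbers of increments of all processes by Theorem~\ref{thm:formula}, and to publish the sum with $\Raise$. This is not enough. One evaluation may count an unfinished increment that a later evaluation misses. Then a new increment may start and finish without changing the published value, which violates condition (ii) of Lemma~\ref{lem:criterion}.

To repair this, each increment begins by reading the published value, which we call its \emph{label}. If $N$ finished increments have labels at least $a$, we want the published value to be at least $a+N$. We enforce this with a separate formula for each window of $O(n^2)$ consecutive labels. For labels that are far apart the plain sum suffices, provided that processes help each other in round-robin order, as in~\cite{Her91}.

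Let $\Sigma$ be a balanced formula that adds up registers $Y_0,\ldots,Y_{n-1}$, which are initially $0$.

Let $B=n^2+2n$. For each $q\geq 0$, let $D_q$ be a balanced binary formula with one leaf for each pair $(a,i)$, where $i$ is a process and $a$ is a non-negative integer with $(q-1)B\leq a<(q+1)B$. We call $a$ the label of the leaf, and order the leaves from left to right by their labels. A leaf initially holds the pair $(0,-\infty)$. To \emph{set} the leaf $(a,i)$ means to write $(1,a+1)$ to it. Each gate maps its left input $(N_1,z_1)$ and its right input $(N_2,z_2)$ to
\[
\bigl(N_1+N_2,\ \max\{z_1+N_2,\ z_2\}\bigr).
\]
By induction, a subformula computes a pair $(N,z)$ with the following meaning. The number $N$ counts its set leaves. The number $z$ is the maximum, over its set leaves $\ell$, of the label of $\ell$ plus the number of its set leaves from $\ell$ to the right, including $\ell$. Thus at the root
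\begin{equation}\label{eq:z}
z=\max_a\ \bigl(a+\text{the number of set leaves with label at least } a\bigr),
\end{equation}
where $a$ ranges over the labels of set leaves.

All these formulas have depth $O(\log n)$. We apply Theorem~\ref{thm:formula} to each of them, on disjoint sets of registers, and we take $\Get$, $\Raise$ and $M$ from Lemma~\ref{lem:level}. A read of the counter returns $\Get$.

\medskip
\noindent\textbf{Increment number $k$ of process $i$}, for $k=1,2,\ldots$
\begin{enumerate}
\item Obtain the label $a\gets\Get$.
\item Write $k$ to $Y_i$. Refresh the leaves $Y_i$ and $Y_{k\bmod n}$ of $\Sigma$. Evaluate $\Sigma$, and let $y$ be the result.
\item For $q=\lfloor a/B\rfloor$ and for $q=\lfloor a/B\rfloor+1$, set the leaf $(a,i)$ of $D_q$ and refresh it, evaluate $D_q$ to get a pair $(N,z)$, and let $y\gets\max\{y,z\}$.
\item Call $\Raise(y)$.
\end{enumerate}

The registers $Y_i$ only grow, and a set leaf stays set. So Theorem~\ref{thm:formula} has a simple meaning here. An evaluation accounts only for writes made before it ends. It accounts for every write to a leaf that was followed by a complete refresh of this leaf before the evaluation started.

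\subsection{Linearizability}

Let $S(\tau)$ be the set of increments that have written to their register $Y_i$ by time $\tau$. Thus $|S(\tau)|=\sum_i Y_i(\tau)$, where $Y_i(\tau)$ is the content of $Y_i$ at time $\tau$. By Lemma~\ref{lem:level}(a), all increments in $S(\tau)$ have labels at most $M(\tau)$. We first show that the published value is never too large.

\begin{lemma}\label{lem:upper}
\begin{enumerate}
\item[(a)] If $\Raise(y)$ starts at step $\tau$, then $y\leq|S(\tau-1)|$.
\item[(b)] For every integer $a$ with $0\leq a\leq M(\tau)$, at least $a$ increments in $S(\tau)$ have labels smaller than $a$. In particular, $M(\tau)\leq|S(\tau)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\tau$. The case $\tau=0$ is trivial.

(a) This is clear if $y$ is a result of evaluating $\Sigma$. Otherwise, by~\eqref{eq:z}, we have $y=a+N$, where $a\leq M(\tau-1)$ and at least $N$ leaves of one formula $D_q$ with labels at least $a$ have been set. Different leaves of $D_q$ are set by different increments. So $S(\tau-1)$ contains $N$ increments with labels at least $a$. By (b) for $\tau-1$, it also contains $a$ increments with smaller labels.

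(b) For $a\leq M(\tau-1)$, use the induction hypothesis. Let $M(\tau-1)<a\leq M(\tau)$. By Lemma~\ref{lem:level}(c), step $\tau$ belongs to a call $\Raise(y)$ with $y\geq a$. By (a), $|S(\tau-1)|\geq a$. All increments in $S(\tau-1)$ have labels at most $M(\tau-1)<a$.
\end{proof}

Next we show that the published value grows fast enough.

\begin{lemma}\label{lem:lower}
If $N$ increments lie within $(\theta,\tau]$, then $M(\tau)\geq M(\theta)+N$.
\end{lemma}

\begin{proof}
Let $P$ be the set of these increments, and assume that it is nonempty. By Lemma~\ref{lem:level}(b), it is enough to find a member of $P$ that computes $y\geq M(\theta)+N$.

Let $N_i$ be the number of members of $P$ that belong to process $i$. Let $I$ be the member of $P$ that is the last to start its evaluation of $\Sigma$, and let $x_i$ be the value of $Y_i$ used by this evaluation. Before it starts, each member of $P$ has written to its own leaf after time $\theta$ and has refreshed this leaf. Hence
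\begin{equation}\label{eq:xi}
x_i\geq Y_i(\theta)+N_i
\end{equation}
for every $i$ with $N_i\geq 1$. In particular, $I$ computes $y\geq N$. This proves the lemma for $\theta=0$ and every $\tau$. Since at most $n$ increments are unfinished at any time, we conclude that for every time $\tau'$
\begin{equation}\label{eq:started}
\text{at most } M(\tau')+n \text{ increments have started by time } \tau'.
\end{equation}

Now let $\theta$ be arbitrary. All members of $P$ have labels at least $M(\theta)$. We consider two cases.

\emph{Case 1: all their labels are smaller than $M(\theta)+B$.} Let $q=\lfloor M(\theta)/B\rfloor+1$. Each of these labels $a$ satisfies $\lfloor a/B\rfloor\in\{q-1,q\}$, so each member of $P$ sets a leaf of $D_q$. These leaves are distinct. Indeed, an increment with label $a$ sees its own leaf and raises $M$ to at least $a+1$, so the labels of one process strictly increase. The member of $P$ that is the last to start evaluating $D_q$ accounts for all $N$ leaves. Taking in~\eqref{eq:z} the smallest label of a member of $P$, we see that it gets $z\geq M(\theta)+N$.

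\emph{Case 2: some member of $P$ has label at least $M(\theta)+B$.} Let $\theta'>\theta$ be the time at which its $\Get$ ends. Then $M(\theta')\geq M(\theta)+B$. By Lemma~\ref{lem:upper}(b), at least $M(\theta)+B$ increments have started by time $\theta'$. By~\eqref{eq:started}, at least $B-n=n(n+1)$ of them started after time $\theta$. So some process started at least $n+1$ increments in $(\theta,\theta']$, and $n$ consecutive increments of this process lie within $(\theta,\theta']$. Their numbers $k$ cover all residues modulo $n$. Therefore each leaf of $\Sigma$ has a refresh that lies within $(\theta,\theta']$.

The increment $I$ starts evaluating $\Sigma$ after time $\theta'$. Hence $x_i\geq Y_i(\theta)$ for all $i$, and~\eqref{eq:xi} holds also when $N_i=0$. Summing over $i$ and using Lemma~\ref{lem:upper}(b), we find that $I$ computes
\[
y\geq|S(\theta)|+N\geq M(\theta)+N. \qedhere
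\]
\end{proof}

Lemmas~\ref{lem:upper}(b), \ref{lem:lower} and~\ref{lem:level}(a) give the three conditions of Lemma~\ref{lem:criterion}. So the counter is linearizable.

\subsection{Step Complexity}\label{sec:steps}

By Lemma~\ref{lem:upper}(a) and~\eqref{eq:started}, a call $\Raise(y)$ that starts at step $\theta$ has $y\leq M(\theta)+n$. So by Lemmas~\ref{lem:level} and~\ref{lem:cost}, each operation consists of at most nine calls of $\Find$ and $O(\log n)$ other steps. In particular, it always takes $O(n)$ steps, and the counter is wait-free.

Four calls of $\Find$ in an increment are made in the formulas $D_q$. The labels of one process strictly increase, so each leaf of $D_q$ is refreshed at most once. Hence $D_q$ receives at most $2Bn$ refreshes in the whole execution. By Lemma~\ref{lem:cost}, its clocks have positions $n^{O(1)}$, and each of these calls takes $O(\log n)$ steps.

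The other calls, at most five per operation, are made on $n+2$ clocks: the clock $F$, and the clocks of the root and the leaves of $\Sigma$. Suppose that at most $m$ increments are started. Then $M\leq m$, and $\Sigma$ receives at most $2m$ refreshes. So these clocks have positions at most $W=O(m\log n)$. Each call takes $O(\min\{n,\log(2+W)\})$ steps, which proves the first item of Theorem~\ref{thm:main}.

For the second item, let $K$ be the number of operations started, so that we may take $W=O(K\log n)$. Extend the execution until all of them finish. Let $\Delta_1,\ldots,\Delta_{5K}$ be the differences $c-f$ from Lemma~\ref{lem:find} for the calls on these $n+2$ clocks, padded with zeros. For one process and one clock, the differences add up to at most $W$. Thus $\sum_j\Delta_j\leq n(n+2)W$, and by concavity of the logarithm
\[
\sum_{j=1}^{5K}\log(2+\Delta_j)\leq 5K\log\left(2+\frac{n(n+2)W}{5K}\right)=O(K\log n).
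\]

For the third item, note that labels are at most $m$, so only the formulas $D_q$ with $q\leq m+1$ are used. In these formulas and in $\Sigma$, the names and values of nodes have $O(\log(n+m))$ bits, and we apply Lemma~\ref{lem:short}. The registers of Lemma~\ref{lem:level} hold single bits or indices of $F$. Theorem~\ref{thm:main} is proved.

\subsection{Another Application}

In a \emph{store-collect} object each process can store a value, and a collect returns one value for each process. We use the following guarantee. The value returned for process $i$ comes from a store of $i$ that started before the collect ended, and it is not older than the last store of $i$ that ended before the collect started. The initial value counts as a store at time $0$.

\begin{corollary}
There is a deterministic wait-free store-collect object from read/write registers in which, if at most $m$ stores are started, each operation takes $O(\log n+\min\{n,\log m\})$ steps. The amortized cost is $O(\log n)$. A register holds $O(n)$ stored values and $O(\log(n+m))$ other bits.
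\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:formula} and Lemma~\ref{lem:short} to a balanced formula with one leaf per process, whose gates concatenate their inputs. A store writes to its leaf and refreshes it. A collect evaluates the formula. The amortized bound follows by the concavity argument of Section~\ref{sec:steps}.
\end{proof}

For comparison, the atomic snapshot of Aspnes et al.~\cite{AACE15}, which has a stronger guarantee, takes $O(\log^3 n)$ steps per update and $O(\log n)$ steps per scan for polynomially many updates.

\section{Conclusion}\label{sec:conclusion}

The main question left open is whether atomic snapshots also admit $O(\log n)$ steps per operation for polynomially many updates. Our proof of linearizability uses that increments are interchangeable, while two evaluations in Theorem~\ref{thm:formula} may see incomparable sets of updates. Another question concerns memory. The bounded counter of~\cite{AAC12} uses only one-bit registers, and we do not know whether logarithmic cost is possible with them. Also, our counter writes to $O(\log n)$ new registers per increment and never reuses them. It would be interesting to get the same step bounds with a number of registers that depends only on $n$.

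\end{document}
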